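# Homomorphisms between surface braid groups come from coverings

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n\ge5$ and arbitrary $m$, we classify the irreducible homomorphisms $B_n(S)\to B_m(T)$ between braid groups of orientable surfaces of finite type, assuming $n\ge6$ when $T$ is the sphere. Apart from those that identify all half twists, they are induced by coverings. If $S$ is closed of genus at least $2$ and $T$ is not the sphere, irreducibility is not needed: every homomorphism has abelian image or is induced by a finite covering $T\to S$. For $n\geq5$, this answers a question of Chen and Salter on holomorphic maps between configuration spaces. It also proves Chen's conjecture on surjections and settles the Fadell–Neuwirth splitting problem for closed hyperbolic surfaces, in the same range.

## 1. Introduction

A *surface* $S$ is a closed connected oriented surface $\bar S$ with a finite, possibly empty, set of punctures removed. Replacing boundary components by punctures does not change braid groups. Let $\mathrm{UConf}_n(S)$ be the space of $n$-element subsets of $S$. Fix base configurations $X\subset S$ and $P\subset T$, and write
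$$B_n(S)=\pi_1(\mathrm{UConf}_n(S),X),\qquad B_m(T)=B(T,P)=\pi_1(\mathrm{UConf}_m(T),P).$$
The Artin generators are $\sigma_1,\dots,\sigma_{n-1}$. Point pushing maps $B(T,P)$ to the mapping class group $\mathrm{Mod}(T,P)$. A homomorphism to either group is *irreducible* if its image preserves no nonempty multicurve in $T\setminus P$.

Let $\pi:\bar T\to\bar S$ be a branched covering of degree $d$, which may reverse orientation. Suppose that $\pi$ is unbranched over $S$ and that $\pi^{-1}(S)\subset T$. Let $C\subset T\setminus\pi^{-1}(S)$, and suppose $P=\pi^{-1}(X)\cup C$. The map $A\mapsto\pi^{-1}(A)\cup C$ induces a homomorphism
$$\pi^!:B_n(S)\to B_{dn+|C|}(T),$$
which we call a *transfer*. Transfers of degree one are given by homeomorphisms, by filling punctures, and by turning punctures into fixed strands.

### Previous results

For the plane, homomorphisms $B_n\to B_m$ were classified by Lin for $m<n$ [Li], by Castel for $m\le n+1$ [Ca], and by Chen, Kordek and Margalit for $m\le 2n$ [CKM], apart from small $n$. The strongest result is due to De Pool, Huxford, Minahan and Schillewaert [DHMS]. They prove that for $n\ge5$, an irreducible homomorphism $B_n\to B_m$ with non-cyclic image has $m=n$ and is an automorphism modulo the centre.

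In positive genus the automorphisms are known (see [An]), but I know of no classification allowing arbitrary $m$. Three special problems have been studied.

- Chen [Ch, Conjecture 1.3] conjectured that there is no surjection $B_n(S)\to B_m(S)$ when $m\neq n$ and $S$ has genus at least $2$. Bellingeri, Gonçalves and Guaschi [BGG] proved this for closed $S$. For punctured $S$ they left open the whole range $3\le n<m$.
- Chen and Salter [CS, Question 1.1] asked whether every holomorphic map between unordered configuration spaces of compact Riemann surfaces of genus at least $2$ comes from a covering.
- Makri [Ma] showed that if one can continuously add $k$ new points to configurations of $n\ge2$ points on a closed surface of genus $g\geq1$, then $n+2g-2$ divides $k$.

### New results

**Theorem A.** *Let $S,T$ be surfaces, let $m\ge1$, and let $n\ge5$, with $n\ge6$ if $T=S^2$. Let $\phi:B_n(S)\to B_m(T)$ be irreducible, with $\phi(\sigma_1)\ne\phi(\sigma_2)$. Then*
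$$\phi(g)=\pi^!(g)\,\zeta(g)$$
*for a transfer $\pi^!$ and a homomorphism $\zeta$. The braids $\zeta(g)$ commute with the image of $\pi^!$, and their mapping classes are deck transformations of $\pi$. If $\chi(T)<0$, then $\phi=\pi^!$.*

For $T\neq S^2$, the condition $\phi(\sigma_1)\ne\phi(\sigma_2)$ says exactly that the image is non-abelian (Lemma 14). The case $S=T=\mathbb R^2$ is the theorem of [DHMS], which we do not use. The surjection $B_4\to B_3$ shows that the bound $n\ge5$ cannot be lowered in general.

**Theorem B.** *Let $S$ be closed of genus at least $2$, let $T\ne S^2$, and let $n\ge5$. Every homomorphism $B_n(S)\to B_m(T)$ either has abelian image or is the transfer of an unbranched covering $T\to S$ of degree $m/n$.*

**Theorem C.** *Let $S,T$ be Riemann surfaces of finite type with $\chi(T)<0$, and let $n\ge5$. Every non-constant holomorphic map $\mathrm{UConf}_n(S)\to\mathrm{UConf}_m(T)$ has the form $A\mapsto\pi^{-1}(A)\cup C$, with $\pi$ and $C$ as above and $\pi$ holomorphic.*

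**Corollary D.** *Let $n\ge5$ and $T\neq S^2$.*

1. *If $B_m(T)$ is non-abelian, it is a quotient of $B_n(S)$ if and only if $m=n$ and $T$ is homeomorphic to $S$ with some (possibly no) punctures filled. In particular, Chen's conjecture holds for $n\ge5$.*
2. *If $S$ is not closed, a homomorphism $B_n(S)\to B_m(T)$ with non-abelian image exists if and only if $m\ge n$ and $\operatorname{genus}T\ge\operatorname{genus}S$.*
3. *If $S$ is closed of genus at least $2$, there is no $k\ge1$ for which one can continuously add $k$ new points to configurations of $n$ points. That is, the generalised Fadell–Neuwirth sequence never splits.*

We do not treat $n\le4$ or non-orientable surfaces. For sources not covered by Theorem B, we describe only one irreducible piece of a reducible homomorphism (Proposition 15).

**Method.** To each arc $\alpha$ in $S$ we attach a union of discs $M_\alpha$ in $T$, using the canonical reduction system of the image of the half twist about $\alpha$. This starting point follows [Ca] and [CKM]. Maximal curves, and a sorting of punctures into types, also appear in [DHMS]. An argument with a wheel on five vertices controls the nesting of the discs (Section 3). An intersection count shows that each disc contains two marked points (Section 4). The cores of the discs then assemble into a covering of $S$ (Section 5).

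## 2. Preliminaries

### 2.1 Arcs in the source

An *arc* is an embedded arc in $S$ that joins two distinct points of $X$ and otherwise misses $X$, taken up to isotopy. Its half twist is $\sigma_\alpha$, and $g\sigma_\alpha g^{-1}=\sigma_{g\alpha}$. The following terms refer to suitable representatives.

- Two arcs are *disjoint* if they have no common point, including endpoints.
- They are *adjacent at $x$* if they meet only in one common endpoint $x$.
- A *chain* $(\gamma,\beta,\delta)$ is an embedded path with these three edges, in this order.
- A *tripod at $x$* consists of three arcs that are pairwise adjacent at $x$.

If $\beta,\gamma$ are adjacent, the arcs $\sigma_\beta^{\pm1}\gamma=\sigma_\gamma^{\mp1}\beta$ are the third sides of the two thin triangles with sides $\beta,\gamma$. Hence for a tripod $\beta,\gamma,\gamma'$ we have $\gamma'=\sigma_\epsilon^{\pm1}\gamma$, where $\epsilon$ joins the far ends of $\gamma,\gamma'$, is adjacent to $\gamma$, and is disjoint from $\beta$.

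**Lemma 1.** *Let $n\ge3$. Suppose disjoint proper arcs $e_1,\dots,e_r$ between punctures cut $S$ into an open disc $D\supset X$. For each $j$, let $\lambda_j$ be an arc crossing $\bigcup e_i$ exactly once, in $e_j$. Then $H=\langle B_n(D),\sigma_{\lambda_1},\dots,\sigma_{\lambda_r}\rangle$ acts transitively on arcs.*

*Proof.* Let $Z$ be the $H$-orbit of the arcs in $D$. Half twists about members of $Z$ lie in $H$. So if two sides of a thin triangle lie in $Z$, the third does too.

Each $\lambda_j$ is adjacent to an arc in $D$, so lies in $Z$ by the braid relation. Applying $B_n(D)$, we obtain all arcs with one crossing.

Suppose $\alpha$ has at least two crossings. Its middle segments are chords of $D$, and its two end segments are slits that do not separate. So a third point of $X$ can be joined in $D\setminus\alpha$ to a middle segment. Surgery along this path gives two arcs, each with fewer crossings, that form a thin triangle with $\alpha$. Induction finishes the proof. ∎

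For closed $S$, Lemma 1 can be applied after removing an auxiliary point. From now on $n\ge5$.

**Lemma 2.**

(a) *For a chain $(\gamma,\beta,\delta)$, the group generated by $\sigma_\delta$ and the $\sigma_\epsilon$ with $\epsilon$ disjoint from $\gamma\cup\beta$ is transitive on the arcs disjoint from $\gamma$.*

(b) *The graph of all arcs, with edges for disjointness, is connected.*

(c) *The graph of arcs ending at $x$, with edges for adjacency at $x$, is connected.*

(d) *The graph of arcs adjacent to $\beta$ at $x$, with edges for forming a tripod with $\beta$, is connected.*

*Proof.* For (a), apply Lemma 1 to $S\setminus\gamma$, with the $e_j$ missing $\beta\cup\delta$. There are $n-3\ge2$ marked points off $\gamma\cup\beta$, so the $\lambda_j$ can be chosen disjoint from $\beta$.

For the rest we use Putman's criterion [Pu]. A vertex-transitive graph is connected if it has a connected subgraph in which each generator of the group fixes some vertex. The groups are $B_n(S)$, $B_{n-1}(S\setminus x)$ and $B_{n-2}(S\setminus\beta)$. Each is generated by the Artin generators and pushes of a single point [Be]. In (b), the subgraph consists of the edges of the standard path through $X$. In (c) and (d), it consists of the edges of a standard star joining $x$ to the moving points. That star has at least three edges, and a generator moves at most two. ∎

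Let $N\trianglelefteq B_n(S)$ be generated by all $\sigma_\alpha\sigma_\beta^{-1}$. It contains every product of half twists with exponent sum zero.

By (b), disjoint pairs $\alpha,\beta$ suffice to generate $N$. Hence $N$ is the normal closure of $\sigma_1\sigma_2^{-1}$. It is perfect, because each such generator lies in a copy of the perfect group $[B_5,B_5]$ (see [Li]).

The group $N$ is transitive on arcs. Any two disjoint arcs $\alpha,\beta$ are exchanged by an element of $N$, which we call a *swap*. In both statements one corrects the exponent sum by a power of $\sigma_\alpha$.

### 2.2 Standard facts about the target

When $T\setminus P$ is hyperbolic, give it a complete metric of finite area. Represent curves, meaning essential non-peripheral simple closed curves, by geodesics.

A *disc* is a closed disc in $T$ bounded by a curve, so it contains at least two points of $P$. If $T=S^2$, we also require it to contain fewer than $|P|/2$ points of $P$. Two discs whose boundaries do not cross are disjoint or nested. Disjointness and inclusion of discs up to isotopy are realised by the geodesic representatives.

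We use the following standard facts; [FM] is a general reference.

**(F1)** The kernel of $B(T,P)\to\mathrm{Mod}(T,P)$ is central, and is trivial if $\chi(T)<0$. If $T\ne S^2$, then $B(T,P)$ is torsion-free.

**(F2) Collapsing.** Let $U$ be a union of disjoint discs $E$. Collapse each to a marked point, giving $(T/U,\bar P)$. The stabiliser of $U$ in $B(T,P)$ maps to $B(T/U,\bar P)$ with kernel $\prod_E B(E,P\cap E)$. This product embeds in $\mathrm{Mod}(T,P)$ as the group of classes supported in $U$.

**(F3) Cutting.** Let $T\neq S^2$, and let $\mathcal R$ be a multicurve none of whose curves bounds a disc. Let $T_i$ be the components of $T\setminus\mathcal R$. Then $\prod_i B(T_i,P\cap T_i)$ embeds in $B(T,P)$ [PR]. It contains every element of the commutator subgroup of $B(T,P)$ that preserves $\mathcal R$.

To see the last statement, realise the braid by an isotopy of $T$. This moves $\mathcal R$ through a loop of submanifolds. By [Gr] the loop is contractible unless $T$ is a torus. On the torus its class is the number $j$ of steps by which it shifts the parallel curves. The total homology class of the braid has intersection number $j|P|$ with $\mathcal R$, so $j=0$ on the commutator subgroup.

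**(F4) Reduction systems** [BLM]. The canonical reduction system $\mathcal S(f)$ is natural under conjugation and is unchanged by taking nonzero powers. No $f$-periodic curve crosses it. On each complementary piece, the first return map is periodic or pseudo-Anosov.

**(F5) Twists.** Let $\tau_a$ be the Dehn twist about $a$. For multicurves $b,c$,
$$i(\tau_a^tb,c)+i(b,c)\ge|t|\,i(a,b)\,i(a,c)$$
by [FM, Proposition 3.4]. If $\tau$ is a multitwist and $b,c$ both cross a curve about which $\tau$ twists nontrivially, then $i(\tau^jb,c)\to\infty$ [Iv, Lemma 4.2].

### 2.3 The main technical statement

An *admissible action* is a homomorphism $\phi:G\to\mathrm{Mod}(T,P)$, where $G$ is a finite-index subgroup of $B_n(S)$ containing $N$. We require $\phi(N)\ne1$ and one of the following:

- $T\ne S^2$, and $\phi|_N$ lifts to a homomorphism $\hat\phi:N\to B(T,P)$;
- $T=S^2$, $n\ge6$, $G=B_n(S)$, and $\phi$ lifts to $\hat\phi:G\to B(T,P)$.

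Since $N$ is perfect, $T\setminus P$ is then hyperbolic. For the same reason, $\phi(N)\neq1$ is equivalent to $\hat\phi(N)\neq1$.

**Theorem 3.** *For every irreducible admissible action there is a transfer $\pi^!:B_n(S)\to B(T,P)$ such that, for all $g\in G$, the mapping class $\pi^!(g)^{-1}\phi(g)$ is a deck transformation of $\pi$.*

Sections 3–5 prove this. Fix an irreducible admissible action. Choose an even $k>0$ with $\sigma_\alpha^k\in G$ for all $\alpha$, and put
$$f_\alpha=\phi(\sigma_\alpha^k),\qquad u_{\alpha\beta}=\phi(\sigma_\alpha\sigma_\beta^{-1}).$$
All objects attached to arcs below are *equivariant*: $\phi(g)$ carries the object of $\alpha$ to that of $g\alpha$.

## 3. The discs of a half twist

**Lemma 4.** *Every curve of $\mathcal S(f_\alpha)$ bounds a disc. Let $\Delta_\alpha$ be the union of these discs. If $\alpha,\beta$ are disjoint, then $u_{\alpha\beta}$ is supported in $\Delta_\alpha\cup\Delta_\beta$. In particular $\Delta_\alpha\neq\emptyset$.*

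*Proof.* Let $\alpha,\beta$ be disjoint. Then $f_\alpha,f_\beta$ commute, so their reduction systems do not cross. Let $\mathcal R_\alpha\subset\mathcal S(f_\alpha)$ consist of the curves that bound no disc.

If $T\ne S^2$, a swap exchanges $\mathcal R_\alpha$ and $\mathcal R_\beta$, and by (F3) it fixes each curve of their union. If $T=S^2$, these curves bisect $P$, and a multicurve contains at most one such curve. In both cases $\mathcal R_\alpha=\mathcal R_\beta$. By Lemma 2(b) this multicurve is invariant under $G$, so it is empty.

*The outer piece is periodic.* Suppose $f_\alpha$ is pseudo-Anosov on $T\setminus\Delta_\alpha$. Since $f_\alpha$ preserves $\Delta_\beta$, we get $\Delta_\beta\subset\Delta_\alpha$, and equality holds by symmetry. As before, $\Delta_\alpha=\emptyset$.

The $f_\alpha$ are then pseudo-Anosov with a common pair of foliations. So $\phi(G)$ is virtually cyclic, and its perfect subgroup $\phi(N)$ is finite.

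- If $T\ne S^2$, the braid $\hat\phi(\sigma_\alpha\sigma_\beta^{-1})$ has a central power, and a swap conjugates it to its inverse. It is therefore torsion, hence trivial. This contradicts $\phi(N)\neq1$.
- If $T=S^2$, then $\phi(N)\cong A_5$. Every homomorphism $B_n\to\mathrm{Aut}(A_5)=\mathfrak S_5$ has cyclic image for $n\ge6$ [Li]. So $\phi(N)$ acts trivially on itself by conjugation, which is absurd.

After enlarging $k$, we may therefore assume that $f_\alpha$ is supported in $\Delta_\alpha$. Put $U=\Delta_\alpha\cup\Delta_\beta$, a union of disjoint discs.

*The case $T\ne S^2$.* Collapsing $U$ turns $\hat\phi(\sigma_\alpha\sigma_\beta^{-1})$ into a braid whose $k$-th power is central. A swap conjugates this braid to its inverse, so it is trivial. Now apply (F2).

*The case $T=S^2$.* Choose $\gamma$ disjoint from $\alpha$ and $\beta$, and collapse $U'=U\cup\Delta_\gamma$. The images of the three half twists generate a finite abelian subgroup of a spherical braid group. That braid group has a unique involution [GV], so the subgroup is cyclic.

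The three mapping classes are thus conjugate rotations about one axis, so they agree up to inversion. Two of them coincide. Applying swaps that fix the third arc, all three coincide. Hence $u_{\alpha\beta}$ is supported in $U'$. On $T/U$ it has finite order and is the identity on a subsurface of negative Euler characteristic, so it is trivial there. ∎

Lemma 4 has the following consequence.

> $(\ast)$ Let $\epsilon$ be disjoint from $\alpha$. If a component $E$ of $\Delta_\alpha$ is not properly contained in a component of $\Delta_\epsilon$, then $u_{\epsilon\alpha}E=E$.

Note also that $\sigma_\epsilon\sigma_\alpha^{-1}$ acts as $\sigma_\epsilon$ on the arcs disjoint from $\alpha$.

**Lemma 5.** *Let $\mathcal E_\alpha$ be an equivariant set of components of $\Delta_\alpha$. Suppose none of them is properly contained in a component of $\Delta_\epsilon$ for any $\epsilon$ disjoint from $\alpha$. Then $\mathcal E_\alpha\cap\mathcal E_\epsilon=\emptyset$ for disjoint $\alpha,\epsilon$.*

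*Proof.* Suppose $E\in\mathcal E_\alpha\cap\mathcal E_\epsilon$. By $(\ast)$ and Lemma 2(a), $E\in\mathcal E_{\epsilon'}$ for every $\epsilon'$ disjoint from $\alpha$. Repeating this and using Lemma 2(b), $E\in\mathcal E_\gamma$ for all $\gamma$. The boundaries of the discs with this property form an invariant multicurve, a contradiction. ∎

Call a component of $\Delta_\alpha$ *top* if it is not contained in $\Delta_\epsilon$ for any $\epsilon$ disjoint from $\alpha$. Let $M_\alpha$ be the union of the top components. By Lemma 5, the components containing the most points of $P$ are top, so $M_\alpha\ne\emptyset$. For disjoint arcs, the definition gives
$$\Delta_\epsilon\cap\partial M_\alpha=\emptyset,\qquad M_\epsilon\cap M_\alpha=\emptyset.\tag{1}$$

For adjacent $\gamma,\beta$, let $K_{\gamma\beta}$ be the union of the components of $\Delta_\gamma$ that meet $\partial M_\beta$.

**Lemma 6.**

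(a) *There is a mapping class $h$ supported in $K_{\gamma\beta}$ with $M_{\sigma_\gamma^j\beta}=h^jM_\beta$ for all $j$.*

(b) *For every chain $(\gamma,\beta,\delta)$, each non-top component of $K_{\gamma\beta}$ lies in $M_\delta$.*

*Consequently, a disc missing $M_\gamma\cup M_\beta\cup M_\delta$ also misses $M_{\sigma_\gamma^{\pm1}\beta}$.*

*Proof.* (a) Choose $\epsilon$ disjoint from $\gamma\cup\beta$. Then $M_{\sigma_\gamma^j\beta}=u_{\gamma\epsilon}^jM_\beta$. Write $u_{\gamma\epsilon}$ as a product of commuting factors, one for each component of $\Delta_\gamma\cup\Delta_\epsilon$. By (1), the factors outside $K_{\gamma\beta}$ fix $M_\beta$.

(b) Let $K$ be a non-top component of $K_{\gamma\beta}$. If $\epsilon$ is disjoint from $\gamma\cup\beta$, then $K\not\subset\Delta_\epsilon$ by (1), so $u_{\epsilon\gamma}K=K$.

Suppose also that $u_{\delta\gamma}K=K$. Then Lemma 2(a) gives $K\not\subset\Delta_{\epsilon'}$ for every $\epsilon'$ disjoint from $\gamma$. This makes $K$ top, a contradiction.

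By $(\ast)$, $K$ is therefore properly contained in a component $K'$ of $\Delta_\delta$. This component also meets $\partial M_\beta$. If it were not top, the same argument for the chain $(\delta,\beta,\gamma)$ would place it in a component of $\Delta_\gamma$. That component would properly contain $K$, which is impossible. ∎

The next lemma is the key step.

**Lemma 7.** *For adjacent $\gamma,\beta$ we have $K_{\gamma\beta}\subset M_\gamma$.*

*Proof.* Let $\beta$ have endpoints $x,y$, with $\gamma$ adjacent at $y$. Suppose a non-top component $K$ of $\Delta_\gamma$ meets $\partial E$, where $E$ is a component of $M_\beta$.

Choose $\delta,\delta'$ at $x$ so that $\gamma\cup\beta\cup\delta\cup\delta'$ is a tree with five vertices. Let $D$ be a regular neighbourhood of this tree. All arcs in this proof lie in $D$.

For $v\in X\cap D$, let $\mathcal C_v$ be the set of discs contained in $M_\eta\cap M_{\eta'}$ for some $\eta,\eta'$ adjacent at $v$. By Lemma 6(b), $K\in\mathcal C_x$.

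*Claim: a disc $L\in\mathcal C_v$ misses $M_\epsilon$ for every $\epsilon$ not ending at $v$.*

Draw $D$ as a wheel with centre $v$, with the other four points on the rim, and with $\eta,\eta'$ as opposite spokes. Each rim arc $\epsilon_1,\dots,\epsilon_4$ is disjoint from $\eta$ or from $\eta'$. So $L$ misses all four $M_{\epsilon_j}$.

Any three consecutive edges of a $4$-cycle form a chain. By Lemma 6, $L$ misses every $M_{\sigma_{\epsilon_i}^{\pm1}\epsilon_j}$. The image of the rim under $\sigma_{\epsilon_i}^{\pm1}$ is again a $4$-cycle, so the argument can be repeated. By induction on word length, $L$ misses $M_{g\epsilon_j}$ for all $g\in\langle\sigma_{\epsilon_1},\dots,\sigma_{\epsilon_4}\rangle$. By Lemma 1 this group is transitive on the arcs of $D\setminus v$. This proves the claim.

Let $w\ne v$. Of two arcs adjacent at $w$, at least one does not end at $v$. So every member of $\mathcal C_v$ is disjoint from every member of $\mathcal C_w$.

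Take $\epsilon$ disjoint from $\beta$, and put $u=u_{\beta\epsilon}$. Then $uE=E$ and $uK\in\mathcal C_y$. If $\partial E\subset K$, then $\partial E\subset K\cap uK$, which is impossible. So both $\partial K$ and $\partial(uK)$ cross $\partial E$.

Let $A$ be the subsurface filled by the boundaries of the members of $\mathcal C_x$. It is $f_\beta$-invariant, since $k$ is even. By (F4), $\partial A$ does not cross $\partial E$. As $\partial E$ crosses $\partial K$, the curve $\partial E$ lies in $A$. But $\partial(uK)$ misses all members of $\mathcal C_x$, so it can be isotoped off $A$. It therefore cannot cross $\partial E$, a contradiction. ∎

Lemmas 6(a) and 7 give:

> **(T)** Let $\beta,\gamma,\gamma'$ be a tripod. Then $M_{\gamma'}=hM_\gamma$ with $h$ supported in $M_\epsilon$, where $\epsilon$ joins the far ends of $\gamma,\gamma'$ and is disjoint from $\beta$. In particular, $h$ is the identity on $M_\beta$.

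**Lemma 8.**

(a) *For adjacent $\beta,\gamma$, the set $M_\beta\cap M_\gamma$ contains no disc. Each of its components contains at most one point of $P$.*

(b) *There are pairwise disjoint sets $P_x\subset P$, for $x\in X$, such that $P\cap M_\beta=P_x\cup P_y$ whenever $\beta$ joins $x$ to $y$.*

(c) *$\Delta_\alpha=M_\alpha$.*

*Proof.* Let $q$ be a disc or a point of $P$ contained in $M_\beta\cap M_\gamma$, where $\beta,\gamma$ are adjacent at $x$. By (T) and Lemma 2(d), $q$ lies in $M_{\gamma'}$ for every $\gamma'$ adjacent to $\beta$ at $x$. Repeating this and using Lemma 2(c), it lies in $M_\alpha$ for every $\alpha$ ending at $x$.

So the collection $\mathcal Q_x$ of such $q$ depends only on $x$. By (1), members of $\mathcal Q_x$ and $\mathcal Q_y$ are disjoint for $x\ne y$.

(a) The components of $M_\beta\cap M_\gamma$ are topological discs. Those containing at least two points of $P$ straighten to the maximal discs of $\mathcal Q_x$, which are therefore disjoint. Their boundaries, over all $x$, form an invariant multicurve. So there are none.

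(b) Let $P_x$ be the set of points in $\mathcal Q_x$. Take $\gamma$ adjacent to $\beta$ at $x$. Then $\gamma''=\sigma_\gamma^{-1}\beta$ is adjacent to $\beta$ at $y$. We have $M_\beta=hM_{\gamma''}$ with $h$ supported in $M_\gamma$. Hence $P\cap M_\beta\subset M_\gamma\cup M_{\gamma''}$, which gives (b).

(c) Let $\epsilon,\beta$ be disjoint, and suppose a component $K$ of $\Delta_\epsilon$ meets $M_\beta$. By (1), $K\subset M_\beta$, so $K$ contains a point of $P_x$ for an endpoint $x$ of $\beta$. Choose $\gamma$ adjacent to $\beta$ at $x$ and disjoint from $\epsilon$. Then $K$ meets $M_\gamma$, so $K\subset M_\gamma$. This contradicts (a). Thus $\Delta_\epsilon\cap M_\beta=\emptyset$.

It follows that a non-top component of $\Delta_\alpha$ is contained in a non-top component of some $\Delta_\epsilon$, with $\epsilon$ disjoint from $\alpha$. If non-top components exist, apply Lemma 5 to those with the most points of $P$ to get a contradiction. ∎

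## 4. Each disc contains two marked points

Write $c_\alpha=\partial M_\alpha$. In this section $\beta$ joins $x$ to $y$, and $E$ denotes a component of $M_\beta$.

**Lemma 9.** *There are equivariant mapping classes $h_\alpha$, supported in $M_\alpha$, such that for all arcs $\alpha,\gamma$*
$$u_{\alpha\gamma}=h_\alpha h_\gamma^{-1},\qquad M_{\sigma_\alpha\gamma}=h_\alpha M_\gamma,\qquad h_{\sigma_\alpha\gamma}=h_\alpha h_\gamma h_\alpha^{-1}.\tag{2}$$
*The restriction $h_E$ of $h_\beta$ to $E$ exchanges $E\cap P_x$ and $E\cap P_y$. Modulo $\tau_{\partial E}$, it is a rotation of finite order.*

*Proof.* For $\gamma$ adjacent to $\beta$ at $x$, let $W_x$ be the set of isotopy classes of the arcs of $c_\gamma\cap E$, with endpoints free on $\partial E$. By (T) and Lemma 2(d), it does not depend on $\gamma$. Define $W_y$ similarly.

Using a chain $(\gamma,\beta,\delta)$, we see that the arcs of $W_x\cup W_y$ are disjoint. By Lemma 8 they cut $E$ into topological discs with at most one marked point each. So the stabiliser of $W_x\cup W_y$ in $B(E,P\cap E)/\langle\tau_{\partial E}\rangle$ is finite, and hence is a cyclic group of rotations. Its preimage in $B(E,P\cap E)$ is abelian.

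For $\epsilon$ disjoint from $\beta$, the class $u_{\beta\epsilon}$ is supported in the disjoint union $M_\beta\cup M_\epsilon$. Let $h_\beta^\epsilon$ be its factor on $M_\beta$. On each $E$, this factor exchanges $W_x$ with $W_y$, and $P_x$ with $P_y$. So the various $h_\beta^\epsilon$ commute.

By Lemma 2(a), any two of the $u_{\beta\epsilon}$ are conjugate within the group that they all generate. Restricting to $M_\beta$ shows that $h_\beta:=h_\beta^\epsilon$ is independent of $\epsilon$.

This gives the first formula in (2) for disjoint arcs, and then for all arcs by Lemma 2(b). The other two follow from equivariance under $\sigma_\alpha\sigma_\gamma^{-1}$. ∎

**Lemma 10.** *We have $h_E^2=\tau_{\partial E}^{t_E}$ for an integer $t_E\ne0$.*

*Proof.* Since $h_E\ne1$ and braid groups of discs are torsion-free, some power of $h_E$ is a nonzero power of $\tau_{\partial E}$. The lemma is clear if $E$ contains two marked points. So assume $|E\cap P_x|\ge2$. Then $|P_z|\ge2$ for all $z\in X$.

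Let $\gamma$ be adjacent to $\beta$ at $x$, with far end $w$. The arcs $\gamma$ and $\sigma_\beta^2\gamma$ bound a bigon containing $\beta$ and $\sigma_\beta\gamma$. Let $\gamma'$ run from $x$, outside this bigon, to a fourth point $w'$. Then $\beta,\gamma,\gamma'$ and $\beta,\sigma_\beta^2\gamma,\gamma'$ are tripods, and $\sigma_\beta\gamma$ is disjoint from $\gamma'$.

Forget the marked points in $P_w\cup P_{w'}$. By (T), the sets $M_\gamma$, $M_{\gamma'}$ and $h_\beta^2M_\gamma$ become isotopic. So $h_\beta M_\gamma$ can now be made disjoint from $M_\gamma$.

The curves of $c_\beta$ remain essential and pairwise non-isotopic, because $P_z$ survives for a fifth point $z$. A power of $h_\beta$ twists nontrivially about each of them, so they form its canonical reduction system.

We have $\gamma=\sigma_\epsilon^{\pm1}\beta$ for an arc $\epsilon$ from $y$ to $w$, and $h_\epsilon$ fixes $P_x$ pointwise. Hence $E'=h_\epsilon^{\pm1}E$ is a component of $M_\gamma$ whose remaining marked points are exactly $E\cap P_x$. After the forgetting, $E'$ is $h_\beta^2$-invariant. By (F4), $\partial E'$ does not cross $\partial E$. Comparing marked points, $E'$ can be isotoped into $E$.

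The rotation $h_E^2$ therefore preserves two disjoint subdiscs of $E$, namely $E'$ and $h_EE'$. It has a fixed point in each, so it is the trivial rotation. ∎

Fix a chain $(\gamma,\beta,\delta)$ with $\gamma$ at $x$. Let $Y$ be the complement of the interior of $M_\beta$ in $T\setminus P$. By Lemmas 8 and 9, $c_\gamma$ crosses every $\partial E$.

**Lemma 11.** *No arc of $c_\gamma\cap Y$ is isotopic in $Y$ to an arc of $c_\delta\cap Y$, with endpoints free on $\partial Y$.*

*Proof.* Suppose there is such an arc. Extend it inside $M_\beta$ to an arc joining two points of $P$, and let $a$ be the boundary of a regular neighbourhood. By the bigon criterion, $a$ crosses $c_\beta$ essentially.

The curve $a$ is fixed by $h_\epsilon$ whenever $\epsilon$ is disjoint from $\beta\cup\gamma$ or from $\beta\cup\delta$. Since $n\geq5$, there is a chain $(\beta,\gamma,\epsilon_0)$ with $\epsilon_0$ disjoint from $\beta\cup\delta$. By Lemma 2(a) and (2), $a$ is fixed by $h_\epsilon$ for every $\epsilon$ disjoint from $\beta$.

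The arc $\sigma_\beta^{2j}\gamma$ is adjacent to $\beta$ at $x$. By Lemma 2(d) and (2), $h_\beta^{2j}c_\gamma$ is the image of $c_\gamma$ under a product of such $h_\epsilon^{\pm1}$. So $i(h_\beta^{2j}c_\gamma,a)=i(c_\gamma,a)$ for all $j$. This contradicts Lemma 10 and (F5). ∎

**Proposition 12.** *Each $E$ contains exactly two points of $P$. Moreover $t_E=\pm1$ and $i(c_\gamma,\partial E)=2$.*

*Proof.* Put $i_E=i(c_\gamma,\partial E)$. This is positive and even. By (T) and by applying $h_\beta$, it is the same for all arcs $\gamma$ adjacent to $\beta$, at either end. Since $N$ is transitive on arcs, $I=\sum_Ei_E$ equals $i(c_\alpha,c_{\alpha'})$ for every adjacent pair $\alpha,\alpha'$. Both arcs $\sigma_\beta^{\pm1}\gamma$ are adjacent to $\delta$, so
$$i(h_\beta^{\pm1}c_\gamma,c_\delta)=I.$$

We claim that for $s=\pm1$,
$$i(h_\beta^sc_\gamma,c_\delta)\ge\sum_E i(h_E^sc_\gamma,c_\delta).\tag{3}$$
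Choose a representative of each $h_E^s$, relative to $\partial E$, that minimises the number $m_E$ of points of $h_E^s(c_\gamma\cap E)\cap c_\delta$. Since $c_\gamma$ and $c_\delta$ are disjoint, $i(h_E^sc_\gamma,c_\delta)\le m_E$. The resulting representative of $h_\beta^sc_\gamma$ meets $c_\delta$ in $\sum m_E$ points. It suffices to show that they form no bigon.

The corners of an innermost bigon lie in $M_\beta$. By minimality the bigon is not contained in $M_\beta$, so $c_\beta$ cuts it. Both multicurves are in minimal position with $c_\beta$, so every cut joins the two sides of the bigon. One of the pieces is then a rectangle in $Y$, contradicting Lemma 11. This proves (3).

Add the two cases of (3), and apply (F5) with $b=h_E^{-1}c_\gamma$. We obtain
$$2\sum_Ei_E\ \ge\ \sum_E\Big(i(h_Ec_\gamma,c_\delta)+i(h_E^{-1}c_\gamma,c_\delta)\Big)\ \ge\ \sum_E|t_E|\,i_E^2 .$$
Since $i_E\ge2$ and $t_E\ne0$, this forces $i_E=2$ and $|t_E|=1$. So $E\cap M_\gamma$ is connected. By Lemma 8(a), $E$ contains one point of $P_x$, and hence one point of $P_y$. ∎

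## 5. Construction of the covering

Each component of $M_\alpha$ has a *core*, the geodesic arc in it that joins its two marked points. Let $\tilde\alpha$ be the union of these cores. If $\alpha$ joins $x$ to $y$, then $\tilde\alpha$ matches $P_x$ bijectively with $P_y$. By Proposition 12:

- $h_\alpha=\prod_a H_a^{t_a}$, where $a$ runs over the cores, $H_a$ is the half twist about $a$, and $t_a=\pm1$;
- if $\alpha,\alpha'$ are disjoint or adjacent, their cores meet only at endpoints.

Let $\beta,\gamma$ be adjacent at $x$, and let $b,c$ be their cores at $p\in P_x$. The identity $\sigma_\beta\gamma=\sigma_\gamma^{-1}\beta$ gives
$$H_b^{t_b}c=H_c^{-t_c}b=H_b^{t_c}c,$$
so $t_b=t_c$. By Lemma 2(c), all cores at $p$ have one sign $t(p)$.

By (2), a thin triangle with sides $\beta,\gamma$ gives an ideal triangle with sides $b,c$, whose third side is a core of the third arc. The two triangles have the same orientation exactly when $t(p)=1$. From now on, read cyclic orders at $p$ counterclockwise if $t(p)=1$, and clockwise otherwise.

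**Lemma 13.** *Let $\gamma,\lambda,\lambda'$ be arcs at $v$ with disjoint interiors, in this counterclockwise order. Suppose the far end $z$ of $\gamma$ is not an endpoint of $\lambda$ or $\lambda'$. Then $\tilde\lambda$ and $\tilde\lambda'$ do not cross. At each $p\in P_v$ the three cores occur in the same order, except that the last two may coincide.*

*Proof.* Let $\mu$ be the third side of the thin triangle filling the sector from $\gamma$ to $\lambda$. The arc $\lambda'$ is adjacent to or disjoint from each of $\gamma$ and $\mu$. So $\tilde\lambda'$ crosses neither $\tilde\gamma$ nor $\tilde\mu$, and it has no endpoint in $P_z$. It therefore cannot enter the interior of any of the corresponding ideal triangles. Both assertions follow. ∎

*Proof of Theorem 3.* Let $O=\bar S\setminus S$ if this set is nonempty. If $S$ is closed, let $O=\{o\}$ for an auxiliary point $o\notin X$.

Choose a graph $\Gamma\subset\bar S\setminus O$ with vertex set $X=\{x_1,\dots,x_n\}$ as follows. Its edges are a path $\alpha_1,\dots,\alpha_{n-1}$ from $v=x_1$ to $w=x_n$, and arcs $\lambda_1,\dots,\lambda_r$ from $v$ to $w$. Each face is an open disc containing one point of $O$. To build $\Gamma$, start from a graph with two vertices and one face, double edges to create more faces, and subdivide one edge. By Lemma 1, the half twists about the edges generate a group transitive on the arcs of $\bar S\setminus O$.

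**Step 1: embedding a cover of $\Gamma$.** Let $\tilde\Gamma$ be the abstract graph with vertex set $\bigcup_xP_x$ and one edge for each pair consisting of an edge $e$ of $\Gamma$ and a core of $\tilde e$. It is a finite cover of $\Gamma$.

Order the edges at $v$ counterclockwise starting from $\alpha_1$, and those at $w$ starting from $\alpha_{n-1}$. By Lemma 13, the natural map $\tilde\Gamma\to T$ has no crossings and weakly preserves these orders. It can fail to be injective only because cores of different $\lambda_i$ coincide.

Suppose a core of $\lambda_i$ equals a core of $\lambda_j$, and $\lambda_i$ precedes $\lambda_j$ at $v$. We claim that $\lambda_j$ precedes $\lambda_i$ at $w$. Suppose not. Let $\eta$ start at $v$, follow the left side of $\lambda_i$ almost to $w$, and then follow $\alpha_{n-1}$ to $x_{n-1}$. This arc can be drawn without crossing $\alpha_1$, $\lambda_i$ or $\lambda_j$, and it lies between $\lambda_i$ and $\lambda_j$ at $v$. By Lemma 13, one of its cores equals the common core. This is impossible, since its cores end in $P_{x_{n-1}}$.

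By the claim, coincident cores can be separated into parallel copies compatibly with the orders at both ends. This gives an embedding $\tilde\Gamma\subset T$ that respects all cyclic orders.

Let $R$ and $\tilde R$ be regular neighbourhoods of $\Gamma$ and $\tilde\Gamma$. The graph covering extends to a covering $\pi:\tilde R\to R$. It preserves orientation on the components where $t=1$, and reverses it on the others.

For each edge $e$, the lift of $\sigma_e$ is $h_e$. By (2) and transitivity,
$$\tilde\alpha\simeq\pi^{-1}(\alpha)\quad\text{for every arc }\alpha\subset R.\tag{4}$$

**Step 2: extending over the faces.** By (4), a curve misses all cores if and only if it can be isotoped off $\tilde R$. The set of such curves is $G$-invariant. Its members that cross no other member form an invariant multicurve, and this includes every essential component of $\partial\tilde R$.

By irreducibility, each component of $\partial\tilde R$ bounds a topological disc in $\bar T$ containing at most one marked point or puncture. This disc contains no component of $\tilde R$, since each component has at least $n$ marked points. Hence $\tilde R$ is connected, and its complement consists of such discs.

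Extend $\pi$ over these discs by coning, taking the marked point or puncture as cone point when there is one. We obtain a branched covering $\pi:\bar T\to\bar S$ that is branched only over $O$. All punctures of $T$, and all points of $C=P\setminus\pi^{-1}(X)$, lie over $O$.

Suppose $S$ is closed. Choose arcs $\lambda,\lambda'$ bounding a bigon $Q$ whose interior contains $o$ and no point of $X$. These arcs are isotopic in $S$. By (4), their lifts at a common starting point are isotopic, so they bound a bigon with no marked point or puncture inside. Every component of $\pi^{-1}(S\setminus Q)$ contains a marked point, so this bigon is a component of $\pi^{-1}(Q)$. Every component of $\pi^{-1}(Q)$ arises in this way. Hence $\pi$ is unbranched over $o$, and no marked point or puncture lies over $o$.

In all cases, $\pi$ and $C$ define a transfer $\pi^!$.

**Step 3: comparing with the transfer.** For $g\in G$, both $\phi(g)$ and $\pi^!(g)$ send $P_x$ to $P_{gx}$ and $\tilde\alpha$ to $\widetilde{g\alpha}$. So $\pi^!(g)^{-1}\phi(g)$ preserves each $P_x$ and each $\tilde e$. It also preserves orientation, and hence the order of parallel copies. It therefore has a representative that restricts to a deck transformation of $\tilde\Gamma\to\Gamma$. By the Alexander trick on the faces, it is isotopic to a deck transformation of $\pi$. ∎

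## 6. Proofs of the main results

*Proof of Theorem A.* Apply Theorem 3, and put $\zeta(g)=\pi^!(g)^{-1}\phi(g)\in B(T,P)$. This braid is the trace $\rho_t(P)$ of an isotopy $\rho_t$ of $T$ from the identity to a deck transformation preserving $C$.

For any loop $A_s$ in $\mathrm{UConf}_n(S)$, the formula
$$(s,t)\mapsto\rho_t\big(\pi^{-1}(A_s)\cup C\big)$$
defines a map of a torus to $\mathrm{UConf}_m(T)$. So $\zeta(g)$ commutes with the image of $\pi^!$, and it follows that $\zeta$ is a homomorphism. Deck transformations have finite order, so (F1) gives $\zeta=1$ when $\chi(T)<0$. ∎

**Lemma 14.** *For $T\ne S^2$, a homomorphism $\phi:B_n(S)\to B_m(T)$ has abelian image if and only if $\phi(N)=1$.*

*Proof.* If the image is abelian, then $\phi(N)=1$ because $N$ is perfect.

Conversely, in $B_n(S)/N$ the common image of the half twists is central, and the quotient by it is $H_1(S)$ [Be]. So if $\phi(N)=1$, the image is a torsion-free nilpotent group.

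The kernel in (F1) is detected by the exponent sum for the plane, and by the total homology class for the annulus and the torus. So $B_m(T)$ embeds in the product of a mapping class group and an abelian group. Its nilpotent subgroups are therefore virtually abelian [BLM]. A torsion-free nilpotent group that is virtually abelian is abelian. ∎

**Proposition 15.** *From any admissible action on $(T,P)$ with $T\ne S^2$, one obtains an irreducible admissible action by finitely many of the following operations:*

1. *collapsing an invariant union of disjoint discs;*
2. *passing to a component of the complement of a nonempty invariant multicurve, and replacing $G$ by the stabiliser of that component.*

*Proof.* Let $\mathcal R$ be a nonempty invariant multicurve. If some of its curves bound no disc, keep only those. By (F3), $\hat\phi(N)\subset\prod_iB(T_i,P\cap T_i)$. One of the projections is nontrivial, and we pass to that $T_i$.

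Otherwise, let $U$ be the union of the discs bounded by $\mathcal R$. If $N$ maps nontrivially to $B(T/U,\bar P)$, collapse $U$. If not, (F2) lets us pass to the interior of one of the discs.

Each operation gives an admissible action on a surface other than the sphere. It lowers the maximal number of curves in a multicurve, so the process stops. ∎

*Proof of Theorem B.* Suppose the image of $\phi$ is non-abelian. Apply Lemma 14, Proposition 15 and Theorem 3. The resulting surface is an unbranched cover of $S$, so it is closed. Operation 2 produces a non-closed surface, so it was never used.

Thus $T$ is closed of genus at least $2$. There is an invariant union $U$ of disjoint discs whose collapse turns $\phi$ into a transfer $\pi^!$, by Theorem A. It remains to show that $U=\emptyset$.

Suppose a component $E$ of $U$ collapses to a point over $x\in X$. Let $H$ be a finite-index subgroup of the pure braid group $P_n(S)$ that fixes $P$ pointwise. Following $E$ gives a homomorphism $\psi:H\to\pi_1(T)$. We have $\pi_*\psi=q_x|_H$, where $q_x:P_n(S)\to\pi_1(S)$ follows the strand at $x$.

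Keep only two strands, both in $E$. The direction from one to the other lifts $\psi$ to the fundamental group of the unit tangent bundle of $T$. So $\psi^*$ kills the Euler class of $T$, which is a nonzero multiple of $\pi^*[S]$. Here $[S]$ generates $H^2(S;\mathbb Q)$. Restriction to a finite-index subgroup is injective on rational cohomology, so $q_x^*[S]=0$ in $H^2(P_n(S);\mathbb Q)$.

The ordered configuration space is aspherical and is the complement of the diagonals in the product $S^{\times n}$. So the kernel of $H^2(S^{\times n};\mathbb Q)\to H^2(P_n(S);\mathbb Q)$ is spanned by the classes of the diagonals. The class of the $(i,j)$ diagonal is the only one with a component in the $(i,j)$ Künneth summand $H^1\otimes H^1$, and that component is nonzero. Hence the pullback of $[S]$ from one factor is not in the kernel. This is a contradiction. ∎

*Proof of Theorem C.* Let $F$ be the map. Take a connected finite cover $V$ of the ordered configuration space of $S$ on which the $m$ points of $F$ become holomorphic maps $F_p:V\to T$, for $p\in P$. The manifold $V$ is quasi-projective.

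Since $\mathrm{Aut}(T)$ is finite, the induced map from $V$ to the moduli space of pointed curves is non-constant. So it is non-constant on some algebraic curve in $V$. The monodromy of a non-constant holomorphic map from a Riemann surface of finite type to moduli space contains two independent pseudo-Anosov classes [DW, Theorem 5.7]. Hence $F_*$ is irreducible with non-abelian image. By Theorem A, it is the transfer of a topological branched covering $\pi_0$.

A holomorphic map from a connected quasi-projective manifold to $T$ that is trivial on $\pi_1$ lifts to the unit disc, so it is constant. It follows that $F_p$ is constant for $p\notin\pi_0^{-1}(X)$. For $p\in\pi_0^{-1}(x_i)$, it follows that $F_p$ is locally constant along the fibres of the $i$-th coordinate.

In the ordered configuration space these fibres are connected. By symmetry in the coordinates,
$$F(A)=C\cup\bigcup_{a\in A}f(a)$$
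for a fixed finite set $C$ and a holomorphic map $f:S\to\mathrm{UConf}_d(T)$.

The space $\tilde S=\{(a,t):t\in f(a)\}$ is an unbranched cover of $S$. It has the same monodromy as $\pi_0$, so it is connected. The sets $f(a)$ are pairwise disjoint and miss $C$, so $\tilde S$ injects holomorphically into $T\setminus C$. An injective holomorphic map between Riemann surfaces of finite type extends to an isomorphism of their compactifications. The projection $\tilde S\to S$ then extends to the required $\pi$. ∎

*Proof of Corollary D.* (1) Filling punctures induces a surjection. Conversely, if $B_m(T)$ is non-abelian, then $T$ minus $m-1$ points is hyperbolic. So $B_m(T)$ contains a pseudo-Anosov point push by Kra's theorem [FM, Theorem 14.6]. A surjection is therefore irreducible.

By Theorem A, its image preserves $C$ and the partition of $P\setminus C$ into the fibres of $\pi$. The image induces every permutation of $P$, so $C=\emptyset$ and $d=1$.

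(2) By Proposition 15 and Theorem 3, a homomorphism with non-abelian image gives an embedding in $T$ of a degree $d$ cover of $S$, with $dn\le m$. This gives both inequalities. Conversely, embed $S$ in the complement of a closed disc in $T$, and add $m-n$ fixed strands in that disc.

(3) Adding $k$ points would give an injective homomorphism $B_n(S)\to B_{n+k}(S)$. By Theorem B, $S$ would cover itself with degree $(n+k)/n>1$. This is impossible because $\chi(S)\ne0$. ∎

## References

- [An] B. H. An, *Automorphisms of braid groups on orientable surfaces*, arXiv:1507.03312.
- [Be] P. Bellingeri, *On presentations of surface braid groups*, J. Algebra 274 (2004).
- [BGG] P. Bellingeri, D. L. Gonçalves, J. Guaschi, *Lower central series, surface braid groups, surjections and permutations*, arXiv:1810.12214.
- [BLM] J. Birman, A. Lubotzky, J. McCarthy, *Abelian and solvable subgroups of the mapping class groups*, Duke Math. J. 50 (1983).
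- [Ca] F. Castel, *Geometric representations of the braid groups*, arXiv:1104.3698.
- [Ch] L. Chen, *Surjective homomorphisms between surface braid groups*, arXiv:1704.05142.
- [CKM] L. Chen, K. Kordek, D. Margalit, *Homomorphisms between braid groups*, arXiv:1910.00712.
- [CS] L. Chen, N. Salter, *Holomorphic maps between configuration spaces of Riemann surfaces*, arXiv:2301.08333.
- [DHMS] R. De Pool, P. Huxford, D. Minahan, J. Schillewaert, *Rigidity of maps between configuration spaces*, arXiv:2607.05826.
- [DW] G. Daskalopoulos, R. Wentworth, *Harmonic maps and Teichmüller theory*, Handbook of Teichmüller Theory I, EMS, 2007.
- [FM] B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton, 2012.
- [Gr] A. Gramain, *Le type d'homotopie du groupe des difféomorphismes d'une surface compacte*, Ann. Sci. École Norm. Sup. 6 (1973).
- [GV] R. Gillette, J. Van Buskirk, *The word problem and consequences for the braid groups and mapping class groups of the 2-sphere*, Trans. Amer. Math. Soc. 131 (1968).
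- [Iv] N. V. Ivanov, *Subgroups of Teichmüller Modular Groups*, AMS, 1992.
- [Li] V. Lin, *Braids and permutations*, arXiv:math/0404528.
- [Ma] S. Makri, *On sections of configurations of points on orientable surfaces*, arXiv:2411.16409.
- [PR] L. Paris, D. Rolfsen, *Geometric subgroups of surface braid groups*, Ann. Inst. Fourier 49 (1999).
- [Pu] A. Putman, *A note on the connectivity of certain complexes associated to surfaces*, Enseign. Math. 54 (2008).
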